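\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{main_theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\o{\omega}
\def\dbar{\bar\partial}
\def\ddbar{\partial\dbar}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cM{\mathcal M}
\def\fg{\mathfrak g}
\def\fm{\mathfrak m}
\def\fa{\mathfrak a}
\def\fp{\mathfrak p}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title{The Geodesic Ray of a Diverging K\"ahler--Ricci Trajectory}
\author{Claude}
\date{Autonomous unpublished manuscript}

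\begin{document}
\maketitle

\begin{abstract}
We show that a diverging K\"ahler--Ricci trajectory on a Fano manifold follows a unique geodesic ray, with sublinear error in the uniform norm, and that Ding's functional is strictly decreasing along this ray. Nothing is assumed about holomorphic vector fields or about the singularities of the limit. On a K--semistable manifold the ray is traversed in logarithmic time and comes from a canonical special test configuration. In this case the Ding functional approaches its infimum at the rate $1/t$, up to a logarithmic factor.
\end{abstract}

\section{Introduction and Main Results}

Let $X$ be a Fano manifold of dimension $n$, and let $\o\in 2\pi c_1(X)$ be a K\"ahler form with Ricci potential $f_\o$. We write $\cH$ for the set of smooth functions $u$ with $\o_u=\o+i\ddbar u>0$. For such $u$ put
$$\MA(u)=\frac{\o_u^n}{\int_X\o^n},\qquad \cL(u)=-\log\int_Xe^{-u+f_\o}\o^n,\qquad \mu_u=e^{\cL(u)-u+f_\o}\o^n.$$
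The Aubin--Mabuchi energy $AM$ is the primitive of $\MA$ with $AM(0)=0$, and $\cF=\cL-AM$ is Ding's functional. The Ricci potential $\rho_u$ of $\o_u$ is given by $\mu_u=e^{\rho_u}\MA(u)$. On $\cH_{AM}=\cH\cap\{AM=0\}$ the K\"ahler--Ricci flow reads
$$\dot r_t=-\rho_t+\int_X\rho_t\MA(r_t),\qquad \rho_t=\rho_{r_t}.$$
By a \emph{weak geodesic} we mean a curve of bounded $\o$--plurisubharmonic (psh) functions whose complexification solves the homogeneous Monge--Amp\`ere equation. These curves are geodesics for all the $L^p$ Mabuchi metrics $d_p$ \cite{ch,da}.

If $X$ has no K\"ahler--Einstein metric, every trajectory $t\to r_t$ diverges. A conjecture going back to La Nave--Tian \cite{lnt}, see \cite[Conjecture 4.10]{ru}, predicts that it is asymptotic to a geodesic ray. Darvas--He \cite[Theorem 2]{dh} found times $t_j\to\infty$ for which the segments from $r_0$ to $r_{t_j}$ converge to a ray, and they call such a ray \emph{weakly asymptotic} to the trajectory. They showed that $\cF$ decreases along their ray, strictly so if $X$ has no holomorphic vector fields. They asked whether the ray is unique, and they expected the decrease to be strict in general.

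Two later developments bear on these questions. When $X$ is K--unstable, Chen--Sun--Wang \cite{csw} extracted from the flow a filtration of the anticanonical ring. It is optimal \cite{ds} and independent of $r_0$ \cite{hl}. When $X$ is K--semistable this filtration is trivial, and the flow converges in the Gromov--Hausdorff sense to the K--polystable degeneration $Y$ of $X$ \cite{cw,csw,lwx}. Assuming that $Y$ is \emph{smooth}, Lam \cite{lam} recently described $r_t$ up to bounded $d_2$--distance by an expansion in $\log t,\log\log t,\dots$, building on Chen--Sun \cite{cs}. His proof uses the Kuranishi theory of $Y$. However, $Y$ can be singular already in dimension three: the Mori--Mukai family 2.26 has a K--semistable member but no smooth K--polystable one \cite{acc}.

Our first result covers all Fano manifolds. Put $\ell(t)=t$ if $X$ is K--unstable, and $\ell(t)=\log t$ if $X$ is K--semistable.

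\begin{main_theorem}\label{thm1}
Suppose $X$ is a Fano manifold with no K\"ahler--Einstein metric, and $t\to r_t\in\cH_{AM}$ is a K\"ahler--Ricci trajectory. There is a non--constant weak geodesic ray $s\to u_s$ with $u_0=r_0$ and $AM(u_s)=0$ such that
\begin{equation}\label{track}
\|r_t-u_{\ell(t)}\|_{\infty}=o(\ell(t)),\qquad t\to\infty.
\end{equation}
This ray has the following properties.
\begin{itemize}
\item[(i)] As $t\to\infty$, the weak geodesics from $r_0$ to $r_t$, parametrized by $[0,\ell(t)]$, converge to $u$ locally uniformly on $[0,\infty)\times X$. In particular, up to its speed, $u$ is the only $d_p$--geodesic ray weakly asymptotic to the trajectory, for any $p>1$.
\item[(ii)] The function $s\to\cF(u_s)$ is strictly decreasing.
\end{itemize}
\end{main_theorem}

This confirms the conjecture, with ``asymptotic'' understood as in \eqref{track}, and it settles both of the questions above. The error cannot be bounded in general. Indeed, take a product trajectory on $X_1\times X_2$, with $X_1$ strictly K--semistable and $X_2$ K--unstable. Its ray is constant in the first factor, while the trajectory moves there by at least $c\log t$.

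The K--unstable case of Theorem \ref{thm1} is a short consequence of \cite{csw}. The work lies in the K--semistable case, where we prove more.

\begin{main_theorem}\label{thm2}
In Theorem \ref{thm1} assume that $X$ is K--semistable, and let $Y$ be its K--polystable degeneration, with arbitrary singularities.
\begin{itemize}
\item[(i)] The ray is induced by a special test configuration with central fibre $Y$. More precisely, there are a basis $\sigma_j$ of some $H^0(X,-mK_X)$ and numbers $\lambda_j\in\Q$ such that
$$\Big\|u_s-\frac1m\log\sum_je^{2\lambda_js}|\sigma_j|^2\Big\|_\infty\le C,$$
and the images of $X$ under $[e^{\lambda_js}\sigma_j]$ converge to $Y$ in the Hilbert scheme.
\item[(ii)] Any two trajectories satisfy $\sup_t\|r_t-r_t'\|_\infty<\infty$. Their rays are parallel, so the test configuration does not depend on $r_0$.
\item[(iii)] There is $C>0$ such that for large $t$,
$$\frac1{Ct}\le\cF(r_t)-\inf\cF\le\frac{C(\log t)^2}t,\qquad\|\rho_t\|_{L^2(\MA(r_t))}\le\frac{C\log t}t.$$
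\end{itemize}
\end{main_theorem}

The proof uses no linear analysis on $Y$. Its main step, Theorem \ref{comparison}, says that near $Y$ the excess $\cF-\inf\cF$ is comparable, up to constant factors, to an explicit integral depending on finitely many parameters. This rests on a form of Berndtsson's curvature formula \cite{b1} in which the K\"ahler metric can be chosen freely. The integral is definable in an o--minimal structure, which forces its sublevel sets to recede in a definite direction. A convexity argument then shows that the flow follows them.

We do not obtain lower order terms, so for smooth $Y$ the expansion of \cite{lam} is finer than \eqref{track}. We expect the optimal errors to be $O(\log t)$ and $O(\log\log t)$ in the two cases, but we do not prove this. For singular $Y$ we also do not know whether our test configuration is the balancing filtration that appears in \cite{lam}.

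\section{Preliminaries}

\subsection{Bergman Potentials and Geodesic Rays}

Along weak geodesics $AM$ is affine and $\cL$ is convex \cite{b2}. By the comparison principle, $s\to\|u_s-v_s\|_\infty$ is convex for any two weak geodesics. We write $I(u,v)=\int_X(u-v)(\MA(v)-\MA(u))$, and recall that $I\le Cd_2$ and $d_2(u,v)\le\|u-v\|_\infty$ \cite{da}.

Call $v\in\cH$ \emph{$A$--regular} if
$$\sup_X(w-v)\le\int_X(w-v)\MA(v)+A$$
for all bounded $\o$--psh functions $w$. Integration by parts gives
\begin{equation}\label{ibp}
\Big|\int_X(w-v)(\MA(v)-\MA(v'))\Big|\le2n\|v-v'\|_\infty.
\end{equation}
Thus a bounded perturbation of $v$ changes $A$ by a bounded amount. If $u,v$ are both $A$--regular, then
\begin{equation}\label{osc}
\osc(u-v)\le I(u,v)+2A\le Cd_2(u,v)+2A.
\end{equation}
If also $AM(u)=AM(v)$, then $u-v$ vanishes somewhere, so this bounds $\|u-v\|_\infty$.

Suppose $-mK_X$ is very ample, and let $\sigma=(\sigma_1,\dots,\sigma_N)$ be a basis of its sections. For $g\in GL_N(\C)$ let $X_g\subset\PP=\PP^{N-1}$ be the image of $X$ under $g\sigma$, and let $[X_g]$ be its point in the Hilbert scheme. Put
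$$\phi_g=\frac1m\log|g\sigma|^2,\qquad\o_{FS}=\frac im\ddbar\log|z|^2,$$
where $|g\sigma|$ is measured with a fixed metric on $-K_X$ of curvature $\o$. Under the identification $X\cong X_g$ we have $\o_{\phi_g}=\o_{FS}$. If $\Ch(X)$ is the Chow form, then by \cite{zh,ps} there is $c_0>0$ such that, uniformly in $g$,
\begin{equation}\label{chow}
AM(\phi_g)=c_0\log|g\cdot\Ch(X)|+O(1).
\end{equation}

Estimates like the next one are known in families, see \cite{dgg}. We include a proof of the form we need.

\begin{lemma}\label{regular}
Let $Z\subset\PP$ be a normal variety. There is $A$ such that $\phi_g$ is $A$--regular whenever $[X_g]$ is close enough to $[Z]$.
\end{lemma}

\begin{proof}
Let $X_{g_j}\to Z$, and let $w_j$ be bounded $\o_{FS}$--psh functions on $X_{g_j}$ with $\sup w_j=0$. We must bound $\int w_j\o_{FS}^n$ from below. Choose a linear projection $\pi$ to $\PP^n$ whose centre misses $Z$. Near $Z$ we have $\pi^*\o_{FS}=\o_{FS}+i\ddbar\theta$ with $\theta$ smooth. Put $w_j'=w_j-\theta$.

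The maximum of $w'_j$ over the fibres of $\pi$ is $\o_{FS}$--psh on $\PP^n$ and has bounded supremum, so it is bounded in $L^1$. Let $Z^\circ$ be the part of $Z$ over the complement of the branch locus. It is connected, and the $X_{g_j}$ converge smoothly along it. No subsequence of $w_j'$ tends to $-\infty$ locally uniformly there, so $w_j'$ is bounded in $L^1_{loc}(Z^\circ)$.

The sum of $w'_j$ over the fibres is $(\deg Z)\o_{FS}$--psh, bounded above, and bounded in $L^1$ on a ball. Hence it is bounded in $L^1(\PP^n)$, that is, $\int w_j'\,\pi^*\o_{FS}^n\ge-C$. We conclude by \eqref{ibp}.
\end{proof}

\begin{lemma}\label{ray}
Let $\Lambda$ be a Hermitian matrix such that $X_{e^{s\Lambda}}$ converges to a normal variety as $s\to\infty$. Put $\chi_s=\phi_{e^{s\Lambda}}-AM(\phi_{e^{s\Lambda}})$. From any $v\in\cH_{AM}$ there issues a weak geodesic ray $u$ with $AM(u_s)=0$ and $\|u_s-\chi_s\|_\infty\le C$.
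\end{lemma}

\begin{proof}
By \eqref{chow}, after adding a scalar to $\Lambda$, the energy $AM(\phi_{e^{s\Lambda}})$ is bounded. So $\chi$ is at bounded distance from a subgeodesic. Let $u^S_s$, $s\in[0,S]$, be the weak geodesic from $v$ to $\chi_S$. The comparison principle gives $w:=u^S_s+C\ge\chi_s$. By Lemma \ref{regular},
$$\sup_X(w-\chi_s)\le\int_X(w-\chi_s)\MA(\chi_s)+A\le(n+1)\big(AM(w)-AM(\chi_s)\big)+A\le C'.$$
Thus $\|u_s^S-\chi_s\|_\infty\le C$ for all $s\le S$. By convexity, $\|u^{S'}_s-u^S_s\|_\infty\le Cs/S$ for $S'>S$. Now let $S\to\infty$.
\end{proof}

\subsection{Diverging K\"ahler--Ricci Trajectories}

Perelman proved that $\rho_t$ is uniformly bounded \cite{st}. Writing $\|\rho_t\|_2$ for the norm in $L^2(\MA(r_t))$, it follows that
\begin{equation}\label{dissipation}
-\frac d{dt}\cF(r_t)=\int_X\rho_t(e^{\rho_t}-1)\MA(r_t)\asymp\|\rho_t\|_2^2\asymp H_t:=\int_X\rho_t\,d\mu_{r_t}.
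\end{equation}
Here $\asymp$ means that the ratio is bounded above and below by positive constants. The quantity $H_t$ is non--increasing \cite{pssw}. If $X$ is K--unstable, then $H_t\ge c>0$ by \cite{ds}. If $X$ is K--semistable, then $\cF$ is bounded below \cite{li}.

\begin{theorem}[\cite{cw}, {\cite[Sections 2 and 3]{csw}}]\label{cswthm}
For a suitable $m$, let $A_t$ be a smooth path in $GL_N(\C)$ such that $A_t\sigma$ is orthonormal for the $L^2$ product of $r_t$.
\begin{itemize}
\item[(i)] $\osc(r_t-\phi_{A_t})\le C$.
\item[(ii)] For a suitable basis $\sigma$ there is a Hermitian matrix $\Lambda$ such that $\log\|(A_te^{-t\Lambda})^{\pm1}\|=o(t)$, and $X_{e^{s\Lambda}}$ converges to a $\Q$--Fano variety.
\item[(iii)] If $H_t\to0$, then the limit set of $[X_{A_t}]$ is contained in $U(N)\cdot[Y]$. Here $Y$ is a K\"ahler--Einstein $\Q$--Fano variety, embedded by an orthonormal basis of $H^0(Y,-mK_Y)$.
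\end{itemize}
\end{theorem}

For the estimate in (ii), recall that \cite[Section 2]{csw} produces matrices $\tilde A_j$ which agree with $A_j$ up to bounded factors, commute with $\Lambda$, and satisfy $\tilde A_j\tilde A_{j-1}^{-1}\to e^\Lambda$.

When $X$ is K--semistable we put $\cD=\cF-\inf\cF$. Then \eqref{dissipation} gives
\begin{equation}\label{tail}
\int_t^\infty\|\rho_{t'}\|_2^2\,dt'\le C\cD(r_t).
\end{equation}
So (iii) applies, and the potentials $r_t$ are uniformly regular by (i) and Lemma \ref{regular}. The next lemma says that the flow behaves like the gradient flow of $\cD$. The underlying observation, that $e^\rho-1-\rho$ is quadratic in $\rho$, is taken from \cite{cht} and \cite[Theorem 1.6]{lam}.

\begin{lemma}\label{evi}
Suppose $X$ is K--semistable, $v\in\cH_{AM}$ is $A$--regular, and $0\le t\le t'$. Then
\begin{align}
d_2(r_{t'},v)&\le d_2(r_t,v)+\sqrt{2t'\cD(v)}+C_A,\label{evi1}\\
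t\,\big(\cD(r_t)-\cD(v)\big)&\le C_A\big(1+d_2(r_0,v)^2+\sqrt{t\cD(v)}\big).\label{evi2}
\end{align}
In particular $\cD(r_t)\to0$. Any two trajectories stay at bounded uniform distance.
\end{lemma}

\begin{proof}
Let $a$ be the initial velocity of the weak geodesic from $r_t$ to $v$, parametrized by $[0,1]$. Then $\int a\MA(r_t)=0$ and $\|a\|_\infty\le\|v-r_t\|_\infty$. Convexity of $\cF$ gives $\int a(e^{\rho_t}-1)\MA(r_t)\le\cD(v)-\cD(r_t)$. Put $d=d_2(r_t,v)$. By Chen's first variation formula \cite{ch} and \eqref{osc},
$$\frac12\frac d{dt}d^2=\int_Xa\rho_t\MA(r_t)\le\cD(v)-\cD(r_t)+C_A(1+d)\|\rho_t\|_2^2.$$
By \eqref{tail}, the maximum $M$ of $d$ on $[t,t']$ satisfies $M^2\le d_2(r_t,v)^2+2t'\cD(v)+C_A(1+M)$. This gives \eqref{evi1}. Integrating over $[0,t]$ and using that $\cD(r_t)$ decreases gives \eqref{evi2}. Every $v\in\cH_{AM}$ is $A$--regular for some $A$, so $\cD(r_t)\to0$.

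For two trajectories we add the two differential inequalities. The terms in $\cD$ cancel, so $d_2(r_t,r_t')$ is bounded. We conclude by \eqref{osc}.
\end{proof}

\subsection{The Second Variation of $\cL$}

The computation below is Berndtsson's \cite{b1}. What matters here is that the K\"ahler form $\eta$ is arbitrary.

\begin{lemma}\label{second}
Let $w_\tau$ be a smooth family of real functions on $X$, with $\tau$ near $0\in\C$. View $\Theta=\o+i\ddbar w$ as a Hermitian form on the $(1,0)$--vectors of the product. For every K\"ahler form $\eta$ on $X$, at $\tau=0$,
$$\partial_\tau\partial_{\bar\tau}\cL(w_\tau)=\min_V\int_X\big(\Theta(\partial_\tau+V)+|\dbar V|_\eta^2\big)\,d\mu_{w_0}.$$
The minimum is over smooth $(1,0)$ vector fields on $X$. It is attained at a field $V^i=\eta^{i\bar j}b_{\bar j}$ with $b\in C^\infty(X,\C)$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_{w_0}=e^{-\varphi}$ in coordinates, and put $\dv V=\partial_iV^i-V^i\varphi_i$. Integrating by parts, we have $\int h\dv V\,d\mu=-\int V(h)\,d\mu$ for any function $h$, and
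$$\int_X|\dv V|^2d\mu=\int_X\big(\varphi_{i\bar j}V^i\overline{V^j}+\partial_{\bar j}V^i\,\overline{\partial_{\bar i}V^j}\big)d\mu.$$
Since $\partial_\tau\partial_{\bar\tau}\cL=\int\partial_\tau\partial_{\bar\tau}w\,d\mu-\Var_\mu(\partial_\tau w)$, it follows that for every $V$,
$$\partial_\tau\partial_{\bar\tau}\cL=\int_X\big(\Theta(\partial_\tau+V)+\partial_{\bar j}V^i\,\overline{\partial_{\bar i}V^j}\big)d\mu-\Var_\mu(\partial_\tau w-\dv V).$$
Pointwise, $\partial_{\bar j}V^i\,\overline{\partial_{\bar i}V^j}\le|\dbar V|_\eta^2$. Equality holds if $\eta_{i\bar k}\partial_{\bar j}V^i$ is symmetric in $j,k$, which is the case for $V^i=\eta^{i\bar j}b_{\bar j}$. The operator $b\to\dv V$ is elliptic and self--adjoint in $L^2(\mu)$, and its kernel consists of the constants. So we can choose $b$ to make the variance vanish.
\end{proof}

\subsection{Constructible Functions}

A function is \emph{constructible} if it is a polynomial in globally subanalytic functions and logarithms of positive such functions. Convergent integrals of constructible functions are constructible in the parameters \cite{clr,cm}. Constructible functions are definable in the o--minimal structure $\R_{an,\exp}$ \cite{dmm}. In that structure a bounded definable function of one variable has a limit at infinity.

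\begin{lemma}\label{expansion}
Let $h$ be constructible on $\R^r_{>0}$, and let $\xi\in\R^r$ have $\Q$--linearly independent coordinates. For $\eta$ near $\xi$ and $s$ large, either $h(e^{s\eta})$ vanishes identically, or
$$h(e^{s\eta})=e^{s\langle w,\eta\rangle}\big(P(s\eta)+O(e^{-cs})\big)$$
with $w\in\Q^r$, $c>0$ and a polynomial $P\ne0$.
\end{lemma}

\begin{proof}
Consider germs of functions of $a\in\R^r_{>0}$ on the sets $\{e^{s\eta}:|\eta-\xi|<\epsilon,\ s>1/\epsilon\}$. Let $\mathcal K$ consist of the germs $a^wF(a^{w_1},\dots,a^{w_l})$, where $F$ is a convergent power series, $w,w_i\in\Q^r$, and $\langle w_i,\xi\rangle<0$.

Distinct monomials $a^w$ have distinct weights $\langle w,\xi\rangle$. So $\mathcal K$ is a ring, and a non--zero element has a leading monomial. Apply Taylor's formula to high order and factor this monomial out. After enlarging the list of the $w_i$, we obtain a representation with $F(0)\ne0$. Hence $\mathcal K$ is an ordered field, closed under roots of positive elements and under restricted analytic functions.

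By \cite[Section 2]{dmm}, a globally subanalytic function is given piecewise by compositions of these operations, and the pieces are defined by sign conditions on such compositions. So its germ lies in $\mathcal K$. Therefore $h$ is a polynomial in $\log a_1,\dots,\log a_r$ with coefficients in $\mathcal K$. It remains to collect the terms with the leading monomial.
\end{proof}

\section{The Ding Functional near the Polystable Limit}

In this section $X$ is K--semistable and has no K\"ahler--Einstein metric. The variety $Y\subset\PP$ is the one in Theorem \ref{cswthm}(iii).

\subsection{Reduction to a Symmetric Space}

Let $G=\mathrm{Aut}^0(Y)$ act on $\C^N$ through its canonical action on $H^0(Y,-mK_Y)$. It is the complexification of $K=G\cap U(N)$ \cite{bbegz}. The stabilizer of $[Y]$ has Lie algebra $\C\oplus\fg$. Let $\fm$ be its orthogonal complement in $\mathfrak{gl}_N$.

Embed the Hilbert scheme in a Grassmannian, using the part $I_k$ of the ideals in a large degree $k$, and then in a projective space. The affine chart centred at $[Y]$ is a representation of $G$, and it splits orthogonally as $\fm\cdot[Y]\oplus W$. For small $w\in W$ and any $\zeta\in\mathfrak{gl}_N$, the tangent vector $\zeta\cdot w$ satisfies
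\begin{equation}\label{transverse}
|\zeta_\fm|\le C\,|\zeta\cdot w\ \mathrm{mod}\ W|.
\end{equation}
The following is the slice argument used in \cite{csw}, applied along a path.

\begin{lemma}\label{slice}
After a change of the basis $\sigma$, the point $x=[X]$ lies in $W\setminus\{0\}$, and there is a path $g_t\in G$, $t\ge t_0$, with $g_tx\to0$ and $\osc(r_t-\phi_{g_t})\le C$.
\end{lemma}

\begin{proof}
Let $K'$ be the stabilizer of $[Y]$ in $U(N)$, and let $\fm'$ be the set of Hermitian matrices in $\fm$. The map $(k,\eta,w)\to ke^\eta w$ identifies a neighbourhood of the zero section of $U(N)\times_{K'}(\fm'\oplus W)$ with a neighbourhood of $U(N)\cdot[Y]$. Lifting the path $[X_{A_t}]$, we write it for $t\ge t_0$ as $h_tx_t$. Here $h_t$ is a smooth path in a compact subset of $GL_N(\C)$, and $W\ni x_t\to0$.

Put $B_t=h_t^{-1}A_t$. Then $\dot B_tB_t^{-1}\cdot x_t=\dot x_t\in W$, so $\dot B_tB_t^{-1}\in\C\oplus\fg$ by \eqref{transverse}. Thus $B_t$ is a scalar multiple of $g_tB_{t_0}$ with $g_t\in G$. Replace $\sigma$ by $B_{t_0}\sigma$. Finally, $x\ne0$ because $X\not\cong Y$.
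\end{proof}

Let $\cM=K\backslash G$, with base point $o=K$. For $y=Kg$ put $\phi_y=\phi_g$ and $\nu(y)=|gx|$, and write $y_t=Kg_t$. On the space $\fp$ of Hermitian matrices in $\fg$ we use the Futaki--Mabuchi inner product
$$\|\xi\|^2=\frac1{\int_X\o^n}\int_Yh_\xi^2\,\o_{FS}^n,\qquad h_\xi=\frac2m\frac{\langle\xi z,z\rangle}{|z|^2}.$$
It is $K$--invariant. By equivariant Riemann--Roch it is rational on the generators of algebraic one--parameter subgroups. It makes $\cM$ a symmetric space of non--positive curvature, with distance $d$ and geodesics $s\to Ke^{s\xi}g$. The sets $\Omega_\epsilon=\{\nu\le\epsilon\}$ are convex.

By the Hilbert--Mumford criterion there is a one--parameter subgroup $\lambda$ of $G$ with $\lambda(S^1)\subset K$ and $\lambda(z)x\to0$ as $z\to0$. Write $\lambda(e^{-s})=e^{s\xi_\lambda}$. The parabolic subgroup $P$ of $\lambda$ preserves the sum $W^+\ni x$ of the positive weight spaces, and $G=KP$. For $y=Kp$ with $p\in P$, the ray
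$$y^s=Ke^{s\xi_\lambda}p,\qquad s\ge0,$$
satisfies $\nu(y^s)\le e^{-s}\nu(y)$.

\begin{lemma}\label{bounds}
If $\epsilon$ is small, the following hold uniformly for $y=Kg$ and $y'$ in $\Omega=\Omega_\epsilon$.
\begin{itemize}
\item[(i)] $\phi_y$ is $A$--regular, and $|AM(\phi_y)|+|\cL(\phi_y)|\le C$.
\item[(ii)] $\mu_{\phi_g}\ge c\,\o_{FS}^n$ on $U\cap X_g$, where $U\subset\PP$ is a fixed small neighbourhood of a smooth point of $Y$.
\item[(iii)] For every $\delta>0$ we have $|d_2(\phi_y,\phi_{y'})-d(y,y')|\le\delta\,d(y,y')+C_\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Regularity is Lemma \ref{regular}. The Futaki invariant of $Y$ vanishes, which means that $G$ fixes the vector $\Ch(Y)$. So $\langle g\cdot\Ch(X),\Ch(Y)\rangle$ does not depend on $g\in G$. On $\Omega$ its modulus is comparable to $|g\cdot\Ch(X)|$. By \eqref{chow}, $AM(\phi_y)$ is bounded. Since $\cF$ is bounded below, $\cL(\phi_y)\ge-C$.

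Let $B$ be the normalization of $\overline{Gx}$. It is affine with a dense orbit, so it has only one closed orbit. Hence there is a single point $0\in B$ over the origin. All fibres of the universal family over $B$ are normal varieties, since this condition is open, invariant and true at $0$. Let $\mathcal X^\circ\to B$ be the locus where the family is smooth.

The line bundle $mK_{\mathcal X^\circ/B}+\mathcal O(1)$ is trivial on the generic fibre. Since $B$ is normal and $\mathcal X^\circ\to B$ is smooth and surjective with irreducible fibres, it is the pull--back of a $G$--line bundle on $B$. By the definition of the action on $\C^N$, the group $G$ acts trivially on the fibre at $0$. As $G$ is reductive, there is an invariant section $\theta$ with $\theta(0)\ne0$. Its zero set is closed and invariant, hence empty.

By invariance, the volume form $e^{-\phi_g+f_\o}\o^n$ on $X_g$ equals $|\theta(gx)|_{FS}^{2/m}$, up to a factor independent of $g$. So it is at least $c\,\o_{FS}^n$ on $U\cap X_g$. This gives $\cL(\phi_y)\le C$, and together with $\cL(\phi_y)\geq -C$ it gives (ii).

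For (iii), move $y,y'$ a bounded distance along their rays. We may then assume that they lie in $\Omega_{\epsilon'}$, with $\epsilon'$ as small as we like. The segment $Ke^{s\xi}g$, $s\in[0,1]$, joining them stays in $\Omega_{\epsilon'}$. Along it the integrals $\int(h_\xi)_\pm^2\o_{FS}^n$ differ from their values on $Y$ by $o(1)\|\xi\|^2$ as $\epsilon'\to0$. The curve $\chi_s=\phi_{e^{s\xi}g}$ has velocity $h_\xi$, so $d_2(\chi_0,\chi_1)\le(1+o(1))\|\xi\|$.

Conversely, let $v_s$ be the weak geodesic from $\chi_0$ to $\chi_1$. As $\chi$ is a subgeodesic, $\dot v_0\ge\dot\chi_0$ and $\dot v_1\le\dot\chi_1$. The distribution of $\dot v_s$ under $\MA(v_s)$ is the same at both ends \cite{b3}. Therefore
$$d_2(\chi_0,\chi_1)^2=\int_X(\dot v_0)_+^2\MA(\chi_0)+\int_X(\dot v_1)_-^2\MA(\chi_1)\ge(1-o(1))\|\xi\|^2.\qedhere$$
\end{proof}

After increasing $t_0$, we have $y_t\in\Omega$ and $\|r_t-\phi_{y_t}\|_\infty\le C$ for $t\ge t_0$.

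\begin{lemma}\label{liouville}
Let $\Gamma$ be a smooth function on $\cM$ that is bounded on $\Omega$ and psh as a function on $G$. Then $\Gamma$ is convex, $\Gamma(y^s)$ decreases to $\inf_\cM\Gamma$ for every $y$, and
$$\Gamma(y)-\inf\Gamma=\int_0^\infty s\,\frac{d^2}{ds^2}\Gamma(y^s)\,ds.$$
\end{lemma}

\begin{proof}
For $\xi\in\fp$ the function $\tau\to\Gamma(Ke^{\tau\xi}g)$ is subharmonic and depends only on $\mathrm{Re}\,\tau$, so $\Gamma$ is convex. Being convex and bounded in $s$, $\Gamma(y^s)$ decreases. Its limit is a bounded psh function of $p$ on the connected algebraic group $P$, hence a constant. This constant is $\inf\Gamma$, and Taylor's formula gives the identity.
\end{proof}

\subsection{Comparison with a Finite Dimensional Integral}

For $\zeta\in\mathfrak{gl}_N$ let $\zeta^\#$ be the induced vector field on $\PP$. By Lemma \ref{second}, for any K\"ahler form $\eta$ on $X\cong X_g$,
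\begin{equation}\label{R}
R_g(\zeta):=\partial_\tau\partial_{\bar\tau}\cL(\phi_{e^{\tau\zeta}g})\Big|_{\tau=0}=\min_V\int_X\big(|\zeta^\#+V|_{FS}^2+|\dbar V|_\eta^2\big)\,d\mu_{\phi_g}.
\end{equation}
This is a non--negative Hermitian form in $\zeta$. Taking $V=0$ gives $R_g(\zeta)\le C|\zeta|^2$. Keeping $V$ and $\eta$ fixed gives
\begin{equation}\label{Rlip}
R_{ag}(a\zeta a^{-1})\asymp R_g(\zeta)\qquad\text{for $a$ in a compact subset of $GL_N(\C)$.}
\end{equation}
Lemma \ref{liouville} applies to the function
$$\psi(y)=\cL(\phi_y)-\inf_{y'\in\cM}\cL(\phi_{y'}),$$
whose second derivative along $Ke^{s\xi}g$ at $s=0$ is $4R_g(\xi)$.

\begin{lemma}\label{harnack}
After shrinking $\Omega$, the following hold for $y=Kg\in\Omega$.
\begin{itemize}
\item[(i)] For $\zeta\in\fg\oplus\fm$ we have $|\zeta\cdot gx|^2\le CR_g(\zeta)$ and $|\zeta|^2\le C\int|\zeta^\#|_{FS}^2\,d\mu_{\phi_g}$.
\item[(ii)] For $\zeta\in\fg$ we have $R_g(\zeta)\le C\psi(y)|\zeta|^2$.
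\item[(iii)] $\psi\ge c\nu^2$ and $|\nabla\psi|\le C\psi$ at $y$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $F\in I_k(X_g)$ have norm one. On $X_g$ we have $|\zeta F|=|dF(\zeta^\#+V)|\le C|\zeta^\#+V|$ for every tangent field $V$. By Lemma \ref{bounds}(ii), the square of the $L^2(U\cap X_g)$ norm of $\zeta F$ is at most $CR_g(\zeta)$. On polynomials of degree $k$ modulo $I_k(X_g)$, this norm is uniformly equivalent to the quotient norm. Indeed, it varies continuously, and it is non--degenerate at the irreducible variety $Y$. The map $F\to\zeta F$ mod $I_k(X_g)$ represents the tangent vector $\zeta\cdot gx$ to the Grassmannian, which proves the first inequality. The second follows from the same continuity argument, because $\zeta^\#$ vanishes on $U\cap Y$ only if $\zeta$ is a scalar.

(ii) We may take $g=p\in P$. Choose one--parameter subgroups $\lambda_j$ of $G$, with $\lambda_j(S^1)\subset K$ and $\lambda_j(e^{-s})=e^{s\xi_j}$, such that the $\xi_j$ span $\fg$. Fix an integer $l$ so large that $|\lambda_j(z)^{\pm1}\lambda(z)^lw|\le|w|$ for $w\in W^+$ and $0<|z|\le1$. The functions
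$$z\to\psi\big(K\lambda_j(z)^{\pm1}\lambda(z)^lp\big)$$
are bounded and subharmonic on the punctured unit disc, and equal to $\psi(y)$ on the unit circle. So they are at most $\psi(y)$. Take $z=1/e$ and put $g'=e^{l\xi_\lambda}p$. Using $\psi\ge0$ and \eqref{Rlip},
$$2\psi(y)\ge\psi(Ke^{\xi_j}g')+\psi(Ke^{-\xi_j}g')-2\psi(Kg')\ge cR_{g'}(\xi_j).$$
As the $\xi_j$ span $\fg$, another use of \eqref{Rlip} proves (ii).

(iii) Since $|\xi_\lambda\cdot px|\ge|px|$, parts (i) and (ii) give $\nu^2\le C\psi$. By (ii), the non--negative convex function $\psi$ satisfies $\nabla^2\psi\le C\psi$ on $\Omega_\epsilon$. Taylor's formula in the direction $-\nabla\psi$ then gives $|\nabla\psi|\le C\psi$ on $\Omega_{\epsilon/2}$.
\end{proof}

\begin{theorem}\label{comparison}
The following hold for $y\in\Omega$, with constants independent of $y$.
\begin{itemize}
\item[(i)] There is $v_y\in\cH_{AM}$ with $\|v_y-\phi_y\|_\infty\le C$ and $\cD(v_y)\le C\psi(y)$.
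\item[(ii)] If $v\in\cH_{AM}$ and $\|v-\phi_y\|_\infty\le A$, then $\psi(y)\le C_A\cD(v)$.
\end{itemize}
\end{theorem}

\begin{proof}
For $0<\delta\le1/2$ put
$$\Gamma_\delta(y)=\min_{u\in\cH}\big[\cL(w)-(1-\delta)AM(u)\big]-\inf\cF,\qquad w=(1-\delta)u+\delta\phi_y.$$
The critical point equation is $\MA(u)=\mu_w$, that is, $\Ric\o_u=(1-\delta)\o_u+\delta\o_{\phi_y}$. This is Aubin's continuity path. As $\cF$ is bounded below, it has a smooth solution, unique up to constants and depending smoothly on $y$ \cite{bm}. The solution is a minimizer by \cite{b2}. Unless stated otherwise, $u$ and $w$ refer to this solution. All constants below are independent of $\delta$.

\emph{Step 1: the second variation.} Let $\zeta\in\fg$, and let $u_\tau$ be any smooth family with $u_0=u$. Put $w_\tau=(1-\delta)u_\tau+\delta\phi_{e^{\tau\zeta}g}$ and $Q(\tau)=\cL(w_\tau)-(1-\delta)AM(u_\tau)$. Let $a=\partial_\tau u_\tau$ at $\tau=0$, and let $V_a$ be minus its $(1,0)$--gradient for $\o_u$. With $\kappa=\partial_\tau\partial_{\bar\tau}u_\tau-|\dbar a|^2_{\o_u}$ we have
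$$(\o+i\ddbar u_\tau)(\partial_\tau+V)=\kappa+|V-V_a|^2_{\o_u},\qquad\partial_\tau\partial_{\bar\tau}AM(u_\tau)=\int_X\kappa\MA(u).$$
Apply Lemma \ref{second} with $\eta=\o_u$. Since $\MA(u)=\mu_w$, the terms in $\kappa$ cancel, and
$$\partial_\tau\partial_{\bar\tau}Q=\min_V\int_X\big((1-\delta)|V-V_a|_{\o_u}^2+\delta|\zeta^\#+V|_{FS}^2+|\dbar V|_{\o_u}^2\big)\,d\mu_w.$$
Write $S_g(\zeta)$ for $\partial_\tau\partial_{\bar\tau}\Gamma_\delta(Ke^{\tau\zeta}g)$ at $\tau=0$. Taking $u_\tau$ to be the family of minimizers, we find a field $V$ with
\begin{equation}\label{Slow}
S_g(\zeta)\ge\delta E_1+E_2,\qquad E_1=\int_X|\zeta^\#+V|_{FS}^2\,d\mu_w,\quad E_2=\int_X|\dbar V|_{\o_u}^2\,d\mu_w.
\end{equation}
In particular $\Gamma_\delta$ is psh on $G$.

For an upper bound, choose $a$ so that $V_a$ attains the minimum in \eqref{R} for $\eta=\o_u$, and take $u_\tau=u+2\,\mathrm{Re}(\tau a)$. The function $Q-\inf\cF$ touches $\Gamma_\delta$ from above at $\tau=0$. Using $V=V_a$ we get
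\begin{equation}\label{Sup}
S_g(\zeta)\le e^{\osc(u-\phi_g)}R_g(\zeta).
\end{equation}

\emph{Step 2: a priori estimates.} Let $y\in\Omega$. Testing the minimum with any $v\in\cH_{AM}$ gives
\begin{equation}\label{Gup}
\Gamma_\delta(y)\le\cD(v)+\delta\|v-\phi_y\|_\infty.
\end{equation}
Next, $\Gamma_\delta(y)=\cD(w)+j(\delta)+\delta AM(\phi_y)$, where
$$j(\beta)=AM\big((1-\beta)u+\beta\phi_y\big)-(1-\beta)AM(u)-\beta AM(\phi_y).$$
The function $j$ is concave on $[0,1]$ and vanishes at both ends. On $[1/4,3/4]$ it satisfies $-j''\ge cI(u,\phi_y)$. Hence $j(\delta)\ge2\delta j(1/2)\ge c\delta I(u,\phi_y)$, and
\begin{equation}\label{Glow}
\cD(w)+c\delta I(u,\phi_y)\le\Gamma_\delta(y)+C\delta.
\end{equation}
So $\Gamma_\delta$ is bounded on $\Omega$, and Lemma \ref{liouville} applies to it. Take $y=y_t$ and $v=r_t$ in \eqref{Gup}, and let $t\to\infty$. Together with \eqref{Glow} this gives $|\inf\Gamma_\delta|\le C\delta$. Put $\Psi_\delta=\Gamma_\delta-\inf\Gamma_\delta$.

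Suppose now that $\Psi_\delta(y)\le A\delta$. Then $I(u,\phi_y)\le C_A$ by \eqref{Glow}. Since $\Ric\o_u\ge\o_u/2$, the Green function of $\o_u$ has a uniform lower bound \cite{bm}, so $u$ is uniformly regular. By \eqref{osc}, $\osc(u-\phi_y)\le C_A$.

The bisectional curvature of $\o_{\phi_y}$ is bounded above by that of $\PP$. By the Chern--Lu inequality, the maximum principle applies to $\log\mathrm{tr}_{\o_u}\o_{\phi_y}-C(u-\phi_y)$ for a large fixed $C$. Altogether,
\begin{equation}\label{apriori}
\osc(u-\phi_y)\le C_A,\qquad\o_{\phi_y}\le C_A\o_u,\qquad\mu_u\asymp\mu_w\asymp\mu_{\phi_y}.
\end{equation}

\emph{Step 3: comparison of Hessians.} We claim that if $y=Kg\in\Omega$ and $\Psi_\delta(y)\le A\delta$, then
\begin{equation}\label{hess}
\frac1{C_A}\,\frac\delta{\delta+\psi(y)}\,R_g(\zeta)\le S_g(\zeta)\le C_AR_g(\zeta),\qquad\zeta\in\fg.
\end{equation}
The upper bound follows from \eqref{Sup} and \eqref{apriori}. For the lower bound take $V$ as in \eqref{Slow}, and view it as a section of $E=T\PP|_{X_g}$. Constants may now depend on $A$.

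The bundle $E$ is Nakano semipositive for the Fubini--Study metric. Give $-K_X$ the metric of curvature $\o_u$, and apply H\"ormander's estimate to $(n,1)$--forms with values in $E\otimes(-K_X)$. By \eqref{apriori}, the squared norm of $\dbar V$ as such a form is at most $CE_2$. So $V$ is within squared $L^2$ distance $CE_2$ of a holomorphic section of $E$. By the Euler sequence, $H^1(X,\mathcal O)=0$ and completeness of the linear system, this section is $-\beta^\#$ for some $\beta=\beta_\fg+\beta_\fm\in\fg\oplus\fm$. Thus
$$\int_X|\beta^\#+V|_{FS}^2\,d\mu_{\phi_g}\le CE_2.$$
Now \eqref{R} with $\eta=\o_u$ gives $R_g(\beta)\le CE_2$. By Lemma \ref{harnack}(i) and \eqref{transverse}, $|\beta_\fm|^2\le CE_2$. Hence $R_g(\beta_\fm)\le CE_2$, and so $R_g(\beta_\fg)\le CE_2$. Lemma \ref{harnack}(i) also gives $|\zeta-\beta|^2\le C(E_1+E_2)$. By Lemma \ref{harnack}(ii) and the boundedness of $\psi$ on $\Omega$,
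$$R_g(\zeta)\le2R_g(\beta_\fg)+2R_g(\zeta-\beta_\fg)\le CE_2+C\psi(y)(E_1+E_2)\le C\Big(1+\frac{\psi(y)}\delta\Big)(\delta E_1+E_2).$$
This proves \eqref{hess}.

\emph{Step 4: integration along rays.} Let $C_1$ be the constant in \eqref{hess} for $A=1$, and put $\delta=2C_1\psi(y)$. This is positive by Lemma \ref{harnack}(iii). If $\delta>1/2$, then (i) holds with $v_y=\phi_y-AM(\phi_y)$.

Otherwise let $s_0\ge0$ be the smallest number with $\Psi_\delta(y^{s_0})\le\delta$. Then \eqref{hess} holds at $y^s$ for all $s\ge s_0$, and Lemma \ref{liouville} gives $\Psi_\delta(y^{s_0})\le C_1\psi(y^{s_0})\le\delta/2$. So $s_0=0$. By \eqref{Glow} and \eqref{apriori}, $v_y=w-AM(w)$ satisfies (i).

For (ii) put $\delta=\cD(v)$. It is positive because $X$ has no K\"ahler--Einstein metric, and we may assume $\delta\le1/2$. By \eqref{Gup}, $\Psi_\delta\le C_A\delta$ at $y$, hence along its whole ray. Write $q(s)=\psi(y^s)$. Since $q''/(\delta+q)\ge(\log(\delta+q))''$, Lemma \ref{liouville} and \eqref{hess} give
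$$C_A\delta\ge\Psi_\delta(y)\ge c_A\delta\int_0^\infty\frac{s\,q''}{\delta+q}\,ds\ge c_A\delta\log\Big(1+\frac{\psi(y)}\delta\Big).$$
Therefore $\psi(y)\le C_A'\delta$.
\end{proof}

\section{Proof of the Main Results}

We keep the assumptions of Section 3 until the proof of Theorem \ref{thm1}. The sets
$$\Sigma_s=\{y\in\Omega:\psi(y)\le e^{-s}\}$$
are non--empty, closed, convex and decreasing in $s$. Let $p(s)$ be the point of $\Sigma_s$ closest to $o$. We first show that these points follow a rational ray.

\begin{proposition}\label{direction}
There is $\xi\in\fp\setminus\{0\}$ such that $d(p(s),Ke^{s\xi})=o(s)$. The eigenvalues of $\xi$ are rational, and $e^{s\xi}x\to0$.
\end{proposition}

\begin{proof}
The function $Z(g)=e^{-\cL(\phi_g)}$ is the integral over $X$ of a density that is semialgebraic in $g$ and in the point of $X$. So $Z$ is constructible. On $\Omega$ we have $\psi\asymp\sup_GZ-Z$. Since $0<\psi(o^s)\to0$, Lemma \ref{expansion} with $r=1$ gives $\alpha>0$ such that
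\begin{equation}\label{decay}
\psi(Ke^{s\xi_\lambda})\le Ce^{-\alpha s}.
\end{equation}
Hence $d(o,p(s))\le Cs$ for large $s$. On the other hand, $\psi(y)\ge c\nu(y)^2\ge ce^{-Cd(o,y)}$ on $\Omega$, so $d(o,p(s))\ge cs$.

Write $p(s)=Ke^{\xi(s)}$ with $\xi(s)\in\fp$. The exponential of Hermitian matrices is definable in $\R_{an,\exp}$, and $d(o,Ke^\eta)=\|\eta\|$. So $s\to\xi(s)$ is definable, and $\xi(s)/s$ converges to some $\xi\ne0$. For $s\le s'\le s+1$ we have $p(s')\in\Sigma_s$, so the projection inequality in $\cM$ gives
$$d(p(s),p(s'))^2\le\|\xi(s')\|^2-\|\xi(s)\|^2=o(s^2).$$
We now use Kaimanovich's theorem \cite{ka}: if a sequence $p_j$ in a symmetric space of non--positive curvature has $d(p_j,p_{j+1})=o(j)$, and its Cartan projections divided by $j$ converge, then $d(p_j,\gamma(j))=o(j)$ for a constant speed ray $\gamma$. We may start $\gamma$ at $o$. The inverse of the exponential map at $o$ is $1$--Lipschitz, so $\gamma(s)=Ke^{s\xi}$. This proves the first claim. It also gives $|e^{s\xi}x|\le e^{o(s)}\nu(p(s))\le e^{-s/2+o(s)}$.

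It remains to prove rationality. Let $T\subset G$ be the smallest algebraic torus whose Lie algebra contains $\xi$, and put $\fa_\xi=\fp\cap\mathrm{Lie}(T)$. In a basis of the cocharacter lattice, the coordinates of $\xi$ are $\Q$--linearly independent. For $\eta\in\fa_\xi$ near $\xi$ we still have $e^{s\eta}x\to0$. By Lemma \ref{expansion} there is a rational linear form $w$ such that
$$\lim_{s\to\infty}\frac1s\log\psi(Ke^{s\eta})=w(\eta)$$
for a dense set of $\eta$ near $\xi$. By Lemma \ref{harnack}(iii), $\log\psi$ is Lipschitz on $\Omega$. So the formula holds for all $\eta$ near $\xi$, and $w(\xi)\le-1$.

Since $d(o,\Sigma_s)=\|\xi\|s+o(s)$, we also have $w(\eta)\ge-\|\eta\|/\|\xi\|$. Equality holds at $\xi$, so $w=-\langle\cdot,\xi\rangle/\|\xi\|^2$. The inner product is rational, hence so is the vector $\xi/\|\xi\|^2$. Its squared norm $\|\xi\|^{-2}$ is then rational, and therefore so is $\xi$.
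\end{proof}

\begin{proposition}\label{rates}
For large $t$ we have $d(o,y_t)\le C\log t$, the estimates of Theorem \ref{thm2}(iii) hold, and the $d_2$--length of the trajectory over $[0,t]$ is at most $C(\log t)^2$.
\end{proposition}

\begin{proof}
The potentials $v_y$ of Theorem \ref{comparison} are uniformly regular. For $v=v_{p(\log t)}$ we have $\cD(v)\le C/t$ and $d_2(r_0,v)\le C\log t$. By \eqref{evi1}, $d_2(r_0,r_t)\le C\log t$, so $d(o,y_t)\le C\log t$ by Lemma \ref{bounds}(iii). By \eqref{evi2}, $\cD(r_t)\le C(\log t)^2/t$. As $H_t$ is non--increasing, \eqref{dissipation} and \eqref{tail} give $t\|\rho_t\|_2^2\le C\cD(r_{t/2})$. This is the bound on $\rho_t$, and integrating it bounds the length.

For the lower bound, fix a large $B$. The trajectory is $d_2$--unbounded, because $\nu(y_t)\to0$. So for large $t$ there is $t_1\in[t_0,t]$ with $d_2(r_{t_1},r_t)=B$. Put $v=v_{y_{t_1}}$. By Theorem \ref{comparison} and Lemma \ref{harnack}(iii),
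$$\cD(v)\le C\psi(y_{t_1})\le C_B\psi(y_t)\le C_B'\cD(r_t).$$
By \eqref{evi1}, $B\le C+\sqrt{2t\cD(v)}$ with $C$ independent of $B$. Choosing $B=C+1$ gives $t\cD(r_t)\ge c$.
\end{proof}

The next argument is a coarse version of the uniqueness proof for Moreau's sweeping process \cite{mo}.

\begin{proposition}\label{sweep}
With $\xi$ as in Proposition \ref{direction}, $d(y_t,Ke^{(\log t)\xi})=o(\log t)$.
\end{proposition}

\begin{proof}
Put $y(s)=y_t$ with $t=\max(e^s,t_0)$. Let $S\to\infty$, and let $s,s'$ range over $[0,S]$. We have $d(o,y(s))\le CS$. Theorem \ref{comparison}(ii) and Proposition \ref{rates} give
\begin{equation}\label{P1}
y(s)\in\Sigma_{s-C\log S}.
\end{equation}
If $q\in\Sigma_{s'}$, then $e^{s'}\cD(v_q)\le C$. So \eqref{evi1} and Lemma \ref{bounds}(iii) show that, for each fixed $B$,
\begin{equation}\label{P2}
d(y(s'),q)\le d(y(s),q)+o(S)\qquad\text{if } s\le s',\ q\in\Sigma_{s'},\ d(o,q)\le BS.
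\end{equation}

\emph{Step 1: bounded variation at scale $S$.} Take an Iwasawa decomposition $G=K\exp(\fa)\mathcal N$ whose closed Weyl chamber contains $\xi_\lambda$. Our convention is that $e^{s\eta}\mathsf ne^{-s\eta}\to1$ as $s\to\infty$, for $\mathsf n\in\mathcal N$ and $\eta$ in the open chamber. Write $y=Ke^{a(y)}\mathsf n(y)$. For such $\eta$ the Busemann function of $Ke^{s\eta}$ is $-\langle a(y),\eta\rangle/\|\eta\|$. Non--positive curvature gives, for $L>0$,
$$0\le d(y,Ke^{L\eta})-L\|\eta\|+\frac{\langle a(y),\eta\rangle}{\|\eta\|}\le\frac{d(o,y)^2}{2L\|\eta\|}.$$

Choose a basis $\eta_i$ of $\fa$ in the open chamber and close to $\xi_\lambda$. By \eqref{decay} and Lemma \ref{harnack}(iii), $Ke^{L\eta_i}\in\Sigma_{\alpha L/2}$ for large $L$. Apply \eqref{P2} with $q=Ke^{BS\eta_i}$, and let first $S\to\infty$ and then $B\to\infty$. We find that each $\langle a(y(s)),\eta_i\rangle$ is non--decreasing in $s$, up to an error $o(S)$. Let $b(s)$ be the sum of these functions. Then $|b|\le CS$, and for $s\le s'$,
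$$\Delta:=\max_{s\le s''\le s'}\|a(y(s''))-a(y(s))\|\le C\big(b(s')-b(s)\big)+o(S).$$

By the length bound in Proposition \ref{rates}, we can sample the path from $y(s)$ to $y(s')$ by points $Ke^{a_i}\mathsf n_i$, $0\le i\le l\le CS^2$, with consecutive distances at most $C$. The matrices $e^{a_0}\mathsf n_{i+1}\mathsf n_i^{-1}e^{-a_0}$ are unipotent and triangular in a fixed basis, and have norm at most $Ce^{C\Delta}$. So their product and its inverse have norm at most $(CS^2e^{C\Delta})^C$. It follows that
\begin{equation}\label{BV}
d(y(s),y(s'))\le C(\Delta+\log S)\le C\big(b(s')-b(s)\big)+o(S).
\end{equation}

\emph{Step 2: comparison with the ray.} Fix an integer $J$. For $0\le j\le J$ put
$$s_j=jS/J,\qquad z_j=y(s_j),\qquad q_j=Ke^{s_j\xi},\qquad e_j=d(z_j,q_j).$$
Applying \eqref{P2} with $q=p(s_{j+1})$ and using Proposition \ref{direction}, we get
$$e_{j+1}\le d(z_j,q_{j+1})+o(S).$$
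Next put $s'=s_{j+1}-C\log S$, so that $z_{j+1}\in\Sigma_{s'}$ by \eqref{P1}. Every point $q$ of the segment $[o,p(s')]$ has $p(s')$ as its projection to $\Sigma_{s'}$. Hence $d(z_{j+1},p(s'))\le d(z_{j+1},q)$. The point $p(s')$ is within $o(S)$ of $q_{j+1}$, so the segment passes within $o(S)$ of $q_j$. Thus
$$e_{j+1}\le d(z_{j+1},q_j)+o(S).$$
Reshetnyak's quadrilateral inequality in $\cM$ says that
$$d(z_j,q_{j+1})^2+d(z_{j+1},q_j)^2\le e_j^2+e_{j+1}^2+2\,d(z_j,z_{j+1})\,d(q_j,q_{j+1}).$$
Combining the last three inequalities,
$$e_{j+1}^2\le e_j^2+\frac{2\|\xi\|S}J\,d(z_j,z_{j+1})+o(S^2).$$
We sum over $j$, using $e_0=O(1)$ and \eqref{BV}. This gives $\limsup_{S\to\infty}e_J^2/S^2\le C/J$ with $C$ independent of $J$. Since $e_J=d(y(S),Ke^{S\xi})$ does not depend on $J$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $X$ is K--unstable, take $\Lambda$ from Theorem \ref{cswthm}(ii). If $X$ is K--semistable, take $\Lambda=\xi$, so that $X_{e^{s\Lambda}}\to Y$ by Proposition \ref{direction}. In both cases
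$$\osc\big(r_t-\phi_{e^{\ell(t)\Lambda}}\big)=o(\ell(t)),$$
by Theorem \ref{cswthm} in the first case and by Proposition \ref{sweep} in the second. Let $u$ be the ray from $r_0$ given by Lemma \ref{ray}. Since $AM(r_t)=AM(u_s)=0$, we obtain \eqref{track}.

We prove (ii), which also shows that $u$ is non--constant. The function $\cF(u_s)$ is convex. If $X$ is K--unstable, then \eqref{dissipation} gives $\cF(u_t)=\cF(r_t)+o(t)\le-ct$ for large $t$. A convex function with negative slope at infinity is strictly decreasing.

If $X$ is K--semistable, then $\cF(u_s)$ is bounded by Lemma \ref{bounds}(i), hence non--increasing. Suppose it is constant for $s\ge s_0$. By the equality case of Berndtsson's theorem \cite{b2}, there are automorphisms $F_s$ of $X$ with $F_s^*\o_{u_s}=\o_{u_{s_0}}$. Write $F_s^*(e^{s\xi}\sigma)=a_s\sigma$ with $a_s\in GL_N(\C)$. Then $X_{a_s}=X_{e^{s\xi}}\to Y$, and $\osc\phi_{a_s}\le C$. After rescaling $a_s$, we have $|a_s\sigma|\asymp|\sigma|$ on $X$. Since $X$ lies in no hyperplane, $a_s$ is bounded. Since the limit $Y$ of $X_{a_s}$ lies in no hyperplane, $a_s^{-1}$ is bounded too. Hence $Y\cong X$, a contradiction.

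For (i), let $v^t$ be the weak geodesic from $r_0$ to $r_t$, parametrized by $[0,\ell(t)]$. By convexity,
$$\|v_s^t-u_s\|_\infty\le\frac s{\ell(t)}\|r_t-u_{\ell(t)}\|_\infty\to0,$$
locally uniformly in $s$. The $d_p$--speeds converge as well. For $p>1$ the weak geodesic is the only $d_p$--geodesic between its endpoints \cite{dl}, so $u$ is the only weakly asymptotic ray.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Diagonalize $\xi$ by a unitary change of basis. Its eigenvalues $\lambda_j$ are rational and $X_{e^{s\xi}}\to Y$, by Proposition \ref{direction}. So a multiple of $\xi$ generates a special test configuration with central fibre $Y$. As $AM(\phi_{e^{s\xi}})$ is bounded, (i) follows from Lemma \ref{ray}.

The first claim of (ii) is in Lemma \ref{evi}. By \eqref{track}, the rays $u,u'$ of two trajectories satisfy $\|u_s-u_s'\|_\infty=o(s)$. This function is convex in $s$, hence bounded. Up to base change, a special test configuration is determined by its non--Archimedean metric, which depends only on the parallelism class of its ray \cite{bbj}. This proves (ii). Part (iii) is contained in Proposition \ref{rates}.
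\end{proof}

\end{document}
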